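\documentclass[12pt]{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\est}{est}

\title{Finding Small Cycles Faster,\\ and Breaking the $mn$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alon, Yuster, and Zwick showed that for any fixed $k$, a $k$-cycle can be found in an $m$-edge graph in time $\Ot(m^{2-1/\lceil k/2\rceil})$. For long odd cycles and long directed cycles this has remained the best worst-case bound, even with fast matrix multiplication. We improve it by a polynomial factor for \emph{every} $k$. In fact, for any $\delta>0$ there is an $\eps>0$ such that the $k$-cycles of a directed or undirected graph can be enumerated with preprocessing time $O(m^{2-1/\lceil k/2\rceil-\eps})$ and delay $O(m^\delta)$.

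The same method breaks the $O(mn)$ bound for all-pairs shortest paths in unweighted undirected graphs, for transitive closure, and for girth, at every density $m\ge n^{1+\delta}$. All of these results come from one data structure: over any fixed finite field, two $n\times n$ matrices can be preprocessed in time $O(n^{2+\delta})$ so that any entry of their product can be reported in time $O(n^{1-\eps})$.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

Finding a cycle of a prescribed constant length $k$ is one of the basic problems on sparse graphs. A \emph{detection} algorithm decides whether such a cycle exists. An \emph{enumeration} algorithm preprocesses the graph and then produces all the $k$-cycles, with a bounded delay before each one. The benchmark for both tasks is the algorithm of Alon, Yuster, and Zwick~\cite{AYZ97}, which lists all $t$ cycles of length $k$ in a directed or undirected $m$-edge graph in time
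\[
        \Ot\bigl(m^{2-1/\lceil k/2\rceil}+t\bigr).
\]

For even cycles in undirected graphs one can do better, because dense graphs must contain such cycles. Yuster and Zwick~\cite{YZ97} detect them in time $O(n^2)$, and Dahlgaard, Knudsen, and St\"ockel~\cite{DKS17} beat the benchmark in terms of $m$. Faster listing algorithms were given by Jin, Vassilevska Williams, and Zhou~\cite{JVZ24}, by Nakos, Ngo, and Panayi~\cite{NNP26}, and by Stern and Zamir~\cite{SZ26}, who enumerate the cycles of each even length up to $16$ after $\Ot(n^2)$ preprocessing.

Odd cycles and directed cycles are not forced by density, and much less is known about them. Stern and Zamir~\cite{SZ26} beat the benchmark for odd $k\le15$ in a range of densities, provided that the graph has no more $(k+1)$-cycles than a typical graph of its density. In the worst case, the known improvements use fast matrix multiplication. For odd $k$, the algorithm of Yuster and Zwick~\cite{YZ04}, as analyzed by Dalirrooyfard, Vuong, and Vassilevska Williams~\cite{DVV21}, gives the exponent $\omega(k+1)/(2\omega+k-1)$. This is below the benchmark only if $\omega<2k/(k-1)$. Even the recent bound $\omega\le9/4$~\cite{Ope26} therefore gives nothing for odd $k\ge9$. The benchmark is also conditionally optimal for combinatorial detection of odd cycles~\cite{LVW18}, and for listing in colored graphs~\cite{BG25}. The hypotheses behind the latter bound were refuted by Alman and Vassilevska Williams~\cite{AV26}, but their refutation does not by itself give an algorithm for long cycles.

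The obstacle is a familiar one. Searching an $m$-edge graph from $n$ sources takes $O(mn)$ time, and matrix multiplication helps only when $mn>n^\omega$. The same obstacle appears in transitive closure, in girth, and in all-pairs shortest paths (APSP) in unweighted undirected graphs. For APSP, for example, the known bounds are $\Ot(n^\omega)$~\cite{Sei95} and $O(mn)$ up to logarithmic factors~\cite{Cha12}. As far as we know, no polynomial improvement over $mn$ was known for any of these problems when $m\le n^{5/4}$. In algebraic terms, the task is to multiply a sparse matrix by a dense one.

\subsection{Our Results}

We first improve the bound of Alon, Yuster, and Zwick for all cycle lengths, with no assumption on the graph or on $\omega$.

\begin{theorem*}[Cycle detection and enumeration]
For every fixed $k\ge3$ and $\delta>0$ there is an $\eps>0$ and a randomized algorithm which, with high probability, enumerates the $k$-cycles of a directed or undirected $m$-edge graph with preprocessing time
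\[
        O\bigl(m^{2-1/\lceil k/2\rceil-\eps}\bigr)
\]
and delay $O(m^\delta)$. In particular, for every $k\ge 3$ there is an $\eps_k>0$ such that a $k$-cycle can be found in time $O(m^{2-1/\lceil k/2\rceil-\eps_k})$.
\end{theorem*}

Next, we beat the bound $mn$ as soon as the average degree is polynomial.

\begin{theorem*}[Breaking the $mn$ barrier]
For every $\delta>0$ there is an $\eps>0$ such that the following problems on unweighted graphs with $n$ vertices and $m$ edges can be solved, with high probability, in time
\[
        O\bigl(mn^{1-\eps}+n^{2+\delta}\bigr):
\]
APSP in undirected graphs (hence also diameter and radius), transitive closure, girth of directed or undirected graphs, and $k$-cycle detection for any fixed $k$.
\end{theorem*}

For $m=n^{1+\gamma}$ with any constant $\gamma>0$, the choice $\delta=\gamma/2$ gives a polynomial improvement over $mn$. For APSP and transitive closure this is the widest possible range of exponents, since the output can have size $\Omega(n^2)$.

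Both theorems rest on the following algebraic result.

\begin{theorem*}[Entries of a matrix product]
Fix a finite field. For every $\delta>0$ there is an $\eps>0$ and deterministic algorithms for the following tasks.
\begin{enumerate}
\item Preprocess two $n\times n$ matrices in time $O(n^{2+\delta})$, so that any entry of their product can then be reported in time $O(n^{1-\eps})$.
\item Multiply an $n\times n$ matrix with $m$ nonzero entries by an arbitrary $n\times n$ matrix in time $O(mn^{1-\eps}+n^{2+\delta})$.
\end{enumerate}
\end{theorem*}

The closest earlier result is the data structure of Alman and Vassilevska Williams~\cite{AV26}; see also~\cite{KL26,Maj26}. For $N\ge D^{18}$, it preprocesses an $N\times D$ and a $D\times N$ integer matrix in time $O(N^2/D^{0.063})$ and reports an entry of their product in time $O(D^{0.437})$. Its preprocessing is below $N^2$ by a small power of $N$, so it pays off only when a fairly dense set of entries is requested. The edges of a graph with $n^{1.01}$ edges are far too few. We preprocess $N$ thin products together at an amortized cost of $N^{1+\delta}$ each, which is almost linear. In exchange, our saving in the query time is much smaller, and we need a field of fixed characteristic.

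Our constants $\eps$ are tiny, and we do not improve the special bounds for even cycles in undirected graphs. Section~\ref{sec:limits} states these limitations.

\subsection{Overview and Organization}

Section~\ref{sec:reductions} reduces all of our results to an \emph{entry-reporting data structure}. Running that data structure backwards multiplies a sparse matrix by a dense one, which advances many graph searches by one step at once. For cycles, we split the vertices by color and degree. We show that one of the two classical strategies already beats the benchmark, except for degree patterns on which the new product applies.

Sections~\ref{sec:tags} and~\ref{sec:construction} build the data structure. We are given $N$ independent thin products. We add up encodings of all the left factors into one table $F$, and encodings of all the right factors into one table $H$. Each table has $N^{2+O(\delta)}$ cells. Each of the $N^3$ possible queries is assigned a small set of cells, a product of two \emph{flats}, and on this set
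\[
        \sum F\cdot H=\text{the requested inner product}+\text{interference}.
\]
The other $N-1$ products all contribute to the interference. However, on the flats of the query they contribute only monomials of atypically low degree. Such monomials are a polynomially small fraction of all monomials, so the interference is an inner product that is polynomially shorter than the requested one.

The way the cross terms cancel generalizes an identity of Sch\"onhage~\cite{Sch81}. The idea of using that identity to split a query into shared work and a short private correction is due to~\cite{AV26}. Reading a polynomial along lines is the standard local decoding of Reed--Muller codes~\cite{Yek12}. Our main new ingredient is a family of polynomials, which we call \emph{tags}, that lets nearly as many products share the tables as there is room for.

Section~\ref{sec:complexity} bounds the running times and discusses what the method does not give.

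\section{Preliminaries}

We work on a word RAM with words of logarithmic size, and write $[N]=\{1,\dots,N\}$. Implicit constants may depend on $k$, on $\delta$, and on the field. The notation $\Ot$ hides polylogarithmic factors, and \emph{with high probability} means with inverse-polynomial error of any fixed degree. Cycles are simple. We may always assume $\delta\le1$.

\paragraph{Layered Graphs:}
A \textbf{layered graph} is a directed graph with disjoint layers $V_0,\dots,V_{k-1}$ in which every edge goes from some $V_i$ to $V_{i+1}$, with indices modulo $k$. Each of its $k$-cycles has one vertex in each layer.

\paragraph{Two Bases:}
Let $\F$ be a field with $s$ elements. The monomials $t^a=\prod_p t_p^{a_p}$, for $a\in\{0,\dots,s-1\}^L$, form the \textbf{monomial basis} of the functions $\F^L\to\F$ (here $0^0=1$). The \textbf{dual basis} $(\psi_a)$ is defined by
\begin{equation}\label{eq:dual}
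        \sum_{t\in\F^L}\psi_a(t)\,t^{c}=\begin{cases}1&a=c,\\0&a\ne c.\end{cases}
\end{equation}
Each $\psi_a$ is a product of univariate dual basis functions. The coefficient of $\psi_0$ in a function $f$ is $\sum_t f(t)$. We write $|a|=\sum_pa_p$.

\paragraph{Yates's Algorithm:}
A Kronecker product of $L$ matrices, each with at most $M$ rows and columns, can be applied to a vector with $O(LM^{L+1})$ operations, by applying one factor at a time~\cite{Yat37}. In particular, for constant $s$, the values of a function on $\F^L$ can be converted to its coefficients with $O(Ls^L)$ operations. Either basis may be used in each variable.

\section{Reductions to Entry Reporting}\label{sec:reductions}

This section states the guarantee of the data structure and derives the three theorems of the introduction from it. Nothing here depends on how the data structure is built.

\subsection{The Entry-Reporting Data Structure}

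\begin{definition}
Given vectors $x_{r,i},y_{r,j}$ of length $D$ over a field, for all $r,i,j\in[N]$, an \emph{entry-reporting data structure} $\cD$ supports:
\begin{itemize}
\item \texttt{construct}: preprocesses the vectors.
\item $\texttt{entry}(r,i,j)$: returns the inner product $\langle x_{r,i},y_{r,j}\rangle$.
\end{itemize}
It is \emph{linear in $x$} if its control flow and memory addresses do not depend on $x$, and every value that depends on $x$ is an input or is computed as $\alpha z+\alpha' z'$ from earlier such values, with scalars $\alpha,\alpha'$ independent of $x$. The scalars may lie in a fixed finite extension field.
\end{definition}

\begin{theorem}\label{thm:core}
Fix a finite field and $\delta\in(0,1]$. There is an $\eps=\eps(\delta)\in(0,1]$ such that for every $N$, and for a suitable $D=O(N^\delta)$, there is a deterministic entry-reporting data structure, linear in $x$, with construction time $O(N^{2+\delta})$ and query time $O(D/N^{\eps})$.
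\end{theorem}

Theorem~\ref{thm:core} is proved in Sections~\ref{sec:tags}--\ref{sec:complexity}. For graph problems, $\eps(\cdot)$ refers to the field $\F_2$.

\subsection{Multiplying a Sparse Matrix by a Dense Matrix}

For cycle enumeration we need a version that handles several rectangular products together.

\begin{theorem}\label{thm:product}
Fix a finite field, $\delta\in(0,1]$, and $\eps=\eps(\delta)$. Let $B,n_1,n_2,n_3,N$ be positive integers with $N\le\min\{n_1,n_2\}$ and $N^\delta\le n_3$, and put
\[
        \Pi=\Bigl(\frac{Bn_1n_2n_3}{N}+N^2\Bigr)N^\delta .
\]
Let $Y_1,\dots,Y_B$ be $n_2\times n_3$ matrices.
\begin{enumerate}
\item Given $n_1\times n_3$ matrices $X_1,\dots,X_B$, after $O(\Pi)$ preprocessing time any entry of any $X_rY_r^{\top}$ can be reported in time $O(n_3/N^\eps)$.
\item Given $n_1\times n_2$ matrices $W_1,\dots,W_B$ as lists of $m$ nonzero entries in total, all products $W_rY_r$ can be computed in time $O(\Pi+mn_3/N^\eps)$.
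\item Boolean products $W_rY_r$ can be computed with high probability within the bound of part~2, times a logarithmic factor.
\end{enumerate}
\end{theorem}

\begin{proof}
For part 1, cut the rows of every $X_r$ and $Y_r$ into groups of $N$, and the columns into groups of $D$, padding with zeros. Since $D=O(n_3)$, this gives $O(Bn_1n_2n_3/(N^2D))$ thin products. Build one copy of $\cD$ for every $N$ of them. There are $O(Bn_1n_2n_3/N^3+1)$ copies, so the total time is $O(\Pi)$. An entry of $X_rY_r^\top$ is the sum of $O(n_3/D)$ answers, each of which costs $O(D/N^\eps)$.

Part 2 follows by the transposition principle (see~\cite{BS83}), whose short proof we include. Treat the entries of the $X_r$ as indeterminates and consider the linear form
\[
        \Lambda(X)=\sum_{r,i,j}W_r[i,j]\,(X_rY_r^\top)[i,j]=\sum_{r,i,p}(W_rY_r)[i,p]\;X_r[i,p].
\]
Part 1 with $m$ queries evaluates $\Lambda$ by $O(\Pi+mn_3/N^\eps)$ instructions of the form $z''=\alpha z+\alpha'z'$. By linearity in $x$, we can write down these instructions within the same time, without knowing $X$. Now maintain an expression for $\Lambda$ as a linear combination of the values in this program, starting with its output. Go through the instructions in reverse order, each time replacing $z''$ by $\alpha z+\alpha'z'$ in constant time. At the end only inputs remain, and their coefficients are the entries of the $W_rY_r$.

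For part 3, replace every nonzero entry of every $W_r$ by an independent random bit and multiply over $\F_2$. An entry of the result is $0$ if the Boolean entry is $0$, and is a uniform bit otherwise. Take the OR of logarithmically many repetitions.
\end{proof}

The case $B=1$ and $n_1=n_2=n_3=N=n$ is the theorem on entries of a matrix product.

\subsection{Color Coding and Degree Classes}\label{sec:color}

We turn to cycles. An undirected edge is replaced by two opposite directed edges, and isolated vertices are discarded. Let $m$ be the number of directed edges.

Following~\cite{AYZ95}, choose $O(\log m)$ independent random colorings of the vertices by $0,\dots,k-1$. With high probability, every $k$-cycle is colored in cyclic order by one of them. For each coloring, and each $k$-tuple of powers of two $m^{\beta_0},\dots,m^{\beta_{k-1}}\in[1,m]$, form a layered graph. Its layer $V_i$ consists of the vertices of color $i$ whose total degree in the input graph lies in $[m^{\beta_i},2m^{\beta_i})$. We keep the edges from each $V_i$ to $V_{i+1}$. Thus
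\begin{equation}\label{eq:layers}
        |V_i|\le2m^{1-\beta_i},\qquad \deg(v)\le2m^{\beta_i}\quad\text{for all }v\in V_i .
\end{equation}
This gives $L=\Ot(1)$ layered graphs, which together contain every $k$-cycle.

It suffices to enumerate the $k$-cycles of each layered graph. Indeed, we preprocess all of them, run the enumerators one after another, and remove repetitions as in~\cite{CK21}. A search tree records the cycles seen so far, and new cycles enter a queue. Each cycle is produced at most $L$ times, so we can release one cycle from the queue after every $L$ productions. This increases the delay by a factor $\Ot(1)$.

The next lemma records the two strategies of~\cite{AYZ97}.

\begin{lemma}\label{lem:classical}
The $k$-cycles of a layered graph with at most $m$ edges satisfying~\eqref{eq:layers} can be enumerated with constant delay after either of the following preprocessing times.
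\begin{enumerate}
\item $\Ot(m^{2-\beta_i})$, for any $i$.
\item $\Ot(m^{1+\beta(I)}+m^{1+\beta(J)})$. Here $I$ and $J$ are the two intervals of layers, possibly empty, that remain after removing any two layers, and $\beta(I)=\sum_{i\in I}\beta_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first bound, search once around the layers from each $u\in V_i$. For every reached vertex, store its reached in-neighbors. The cycles through $u$ are then read backwards from $u$ without dead ends.

For the second bound, list the paths between the two removed layers that run through $I$, and those that run through $J$. A path is determined by its first edge and an out-neighbor of each internal vertex, which gives the stated number of paths. Sort both lists by endpoints, and keep the endpoint pairs that occur in both. For each such pair, output all combinations of two paths.
\end{proof}

\subsection{Enumerating Cycles}

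\begin{theorem}\label{thm:layered}
For every $k\ge3$ and $\delta\in(0,1]$ there is a $\zeta>0$ such that, with high probability, the $k$-cycles of a layered graph with at most $m$ edges satisfying~\eqref{eq:layers} can be enumerated with preprocessing time $\Ot(m^{2-1/\lceil k/2\rceil-\zeta})$ and delay $\Ot(m^{\delta/2})$.
\end{theorem}

Together with Section~\ref{sec:color}, this proves the theorem on cycle detection and enumeration, with $\eps=\zeta/2$.

\begin{proof}
Let $\kappa=\lceil k/2\rceil$ and $\mu=1/\kappa\le1/2$. Define
\[
        \tau_0=\min\Bigl\{\frac\delta4,\frac\mu8\Bigr\},\qquad
        \tau_{p+1}=\frac{\tau_p}{4}\,\eps\Bigl(\frac{\tau_p}{2}\Bigr),\qquad
        \zeta=\min\Bigl\{\frac{\tau_{k+1}}4,\frac{\mu}{4\kappa+4}\Bigr\}.
\]
Rotate the layers so that $\beta_0=\max_i\beta_i$.

\paragraph{Case 1: $|\beta_0-\mu|\ge\zeta$.}
If $\beta_0\ge\mu+\zeta$, use the first bound of Lemma~\ref{lem:classical}. If $\beta_0\le\mu-\zeta$, use the second bound with $|I|,|J|\le\kappa-1$. The exponent is then at most $1+(\kappa-1)(\mu-\zeta)\le2-\mu-\zeta$.

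\paragraph{Case 2: $|\beta_0-\mu|<\zeta$, and $\beta_i+\beta_{i+1}\le3\mu/4$ for some $i$.}
Use the second bound again. For $k\ge4$, let $I$ consist of $\kappa\le k-2$ layers including $i$ and $i+1$, so that $|J|\le\kappa-2$. For $k=3$, take $I=\{i\}$ and $J=\varnothing$. In both cases the exponent is at most
\[
        1+(\kappa-2)(\mu+\zeta)+\tfrac34\mu\le2-\mu-\zeta .
\]

\paragraph{Case 3: $|\beta_0-\mu|<\zeta$, and $\beta_i+\beta_{i+1}>3\mu/4$ for all $i$.}
Here we search from all vertices of $V_0$ at once. One of the $k+1$ disjoint intervals $[\tau_{p+1},\tau_p)$, $0\le p\le k$, contains no $\beta_i$. Denote it by $[\tau',\tau)$. Call a layer \emph{light} if $\beta_i<\tau'$ and \emph{heavy} if $\beta_i\ge\tau$. The layer $V_0$ is heavy, and no two light layers are adjacent. We cut the layered graph open at $V_0$, so that it runs from $V_0$ to a copy $V_k$ of $V_0$.

Let $V_i,V_j$ be consecutive heavy layers, so $j\in\{i+1,i+2\}$. A \emph{link} is a path from some $w\in V_i$ to some $v\in V_j$, and we then call $w$ a \emph{predecessor} of $v$. There are $O(m^{1+\tau'})$ links, and we list them, grouped by endpoints. Each $v$ has $O(m^{\beta_j+\tau'})$ predecessors. Put $\sigma=\beta_i+\beta_j$. Since $\beta_j\ge\beta_{i+1}$,
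\begin{equation}\label{eq:sigma}
        \tfrac34\mu<\sigma\le2\beta_0\le1+2\zeta .
\end{equation}

\paragraph{One Step of the Search:}
Suppose we know the Boolean matrix $Y$ in which $Y[w,u]=1$ if and only if $w\in V_i$ is reachable from $u\in V_0$. For $i=0$ this is the identity matrix. Set
\[
        B=\lceil m^{\beta_j-\tau}\rceil,\qquad N=\lceil m^{1-\sigma+\tau}\rceil .
\]
By~\eqref{eq:sigma} and $\zeta\le\tau/4$, we have $1-\sigma+\tau\ge\tau/2$, and so $m^{\tau/2}\le N\le m$.

Assign each vertex of $V_i$ independently to one of $B$ random parts. By the Chernoff bound, with high probability every part has $\Ot(N)$ vertices, and every $v\in V_j$ has $\Ot(m^{\tau+\tau'})$ predecessors in each part. Let $W_r$ be the predecessor matrix between $V_j$ and part $r$, and let $Y_r$ consist of the rows of $Y$ in part $r$.

We compute all the Boolean products $W_rY_r$ by Theorem~\ref{thm:product}, with $\tau/2$ in place of $\delta$. After padding, the dimensions are
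\[
        n_1=\lceil2m^{1-\beta_j}\rceil,\qquad N\le n_2=\Ot(N),\qquad n_3=\lceil2m^{1-\beta_0}\rceil .
\]
We have $N\le n_1$ because $\beta_i\ge\tau$, and $N^{\tau/2}\le n_3$ because $\tau/2\le1-\beta_0$. So the theorem applies, and the time is
\[
        \Ot\Bigl((Bn_1n_3+N^2)\,m^{\tau/2}+m^{1+\tau'}n_3\,N^{-\eps(\tau/2)}\Bigr).
\]
We bound the three quantities in this expression.
\begin{itemize}
\item $Bn_1n_3=O(m^{2-\beta_0-\tau})$, because $\beta_j\ge\tau$.
\item $N^2=O(m^{2-2\sigma+2\tau})=O(m^{2-\beta_0-\tau})$, because $2\sigma>\frac32\mu\ge\beta_0+3\tau$.
\item $N^{-\eps(\tau/2)}\le m^{-2\tau'}$, by $N\ge m^{\tau/2}$ and the definition of $\tau'$.
\end{itemize}
The time is therefore $\Ot(m^{2-\beta_0-\tau'})$. Since $\tau'\ge4\zeta$ and $\beta_0>\mu-\zeta$, this is $\Ot(m^{2-\mu-\zeta})$.

The OR of the $B$ products is the reachability matrix of $V_j$, so the search can continue. Within the same time we store, for every pair $(v,u)\in V_j\times V_0$, the list of parts $r$ with $(W_rY_r)[v,u]=1$. We also store the predecessors of each $v$ grouped by part. After at most $k$ steps, we list the vertices $u\in V_0$ that reach their own copy in $V_k$.

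\paragraph{Enumeration:}
For each listed $u$, walk backwards from its copy. At a vertex $v$, go through the parts stored for $(v,u)$. In each part, scan the predecessors $w$ of $v$. For every $w$ that is reachable from $u$, and every link from $w$ to $v$, recurse on $w$.

This produces each cycle through $u$ exactly once. Every scanned part contains a reachable predecessor, so there are no dead ends. Between two outputs we therefore scan $O(k)$ parts, and the delay is $\Ot(m^{\tau+\tau'})\le\Ot(m^{\delta/2})$.
\end{proof}

\subsection{Distances, Reachability, and Girth}

We now prove the theorem on the $mn$ barrier. The sampling below follows Ullman and Yannakakis~\cite{UY91}, and the use of distance residues follows Seidel~\cite{Sei95}.

Let $\eps_0=\eps(\delta/2)$. By Theorem~\ref{thm:product}, a Boolean product of the adjacency matrix $A$ with any $n\times n$ matrix takes time
\[
        M=\Ot\bigl(n^{2+\delta/2}+mn^{1-\eps_0}\bigr).
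\]
Let $\gamma=\min\{\eps_0/3,\delta/5\}$ and $\Delta=\lceil n^\gamma\rceil$. Then
\begin{equation}\label{eq:budget}
        (m+n)n/\Delta+\Delta^2M=\Ot\bigl(mn^{1-\gamma}+n^{2+0.9\delta}\bigr).
\end{equation}
Let $U$ contain each vertex independently with probability $\Theta(\Delta^{-1}\log n)$. With high probability $|U|=\Ot(n/\Delta)$, and $U$ meets each of any $n^{O(1)}$ fixed sets of at least $\Delta$ vertices.

\begin{lemma}\label{lem:apsp}
APSP in an unweighted undirected graph can be solved within time~\eqref{eq:budget}.
\end{lemma}

\begin{proof}
Joining the components by bridges changes no distance inside a component, so assume the graph is connected. Run a breadth-first search from every vertex of $U$. Each vertex $u$ has some $c(u)\in U$ within distance $\Delta$. Hence the known value $p(u,v)=\dist(c(u),v)$ differs from $\dist(u,v)$ by at most $\Delta$.

Start with $\est(u,v)=\dist(u,v)$ for $v\in U\cup\{u\}$, and $\est(u,v)=\infty$ otherwise. In one round, we compute $1+\min_{w:\,wv\in E}\est(u,w)$ for all $u,v$. This value replaces $\est(u,v)$ if it is smaller, provided that it is at most $p(u,v)+\Delta$. Estimates never fall below the distances, and the proviso never rejects a true distance. A fixed shortest path from $u$ to $v$ has a vertex of $U\cup\{u\}$ at most $\Delta$ edges before $v$. So all estimates are exact after $\Delta$ rounds.

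To implement a round, note that the finite values $\est(u,w)$ at the neighbors $w$ of $v$ all lie within $\Delta+1$ of $p(u,v)$. They are thus determined by their residues modulo $2\Delta+3$. For each residue $\rho$, let $Y_\rho[w,u]=1$ if $\est(u,w)$ is finite and congruent to $\rho$. The Boolean products $AY_\rho$ tell us which residues occur, and hence the minimum. A round costs $O(\Delta M)$.
\end{proof}

\begin{lemma}
The girth of an unweighted directed or undirected graph can be computed, and a $k$-cycle can be detected, within time~\eqref{eq:budget}.
\end{lemma}

\begin{proof}
In a directed graph, compute the Boolean powers $A,\dots,A^\Delta$ by repeated multiplication by $A$. The first power with a nonzero diagonal entry gives the girth. If there is none, then a shortest cycle, if one exists, meets $U$, and breadth-first searches from $U$ find its length.

In an undirected graph, a shortest even cycle can be found in $O(n^2)$ time~\cite{YZ97}. The length of a shortest odd cycle is the minimum of $2\dist(u,v)+1$ over all vertices $u$ and edges $vw$ with $\dist(u,v)=\dist(u,w)<\infty$. The distances from $u$ to adjacent vertices are equal exactly when they are congruent modulo $3$. After Lemma~\ref{lem:apsp}, three Boolean products therefore find all the relevant pairs $(u,v)$.

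Finally, for each of the $O(\log n)$ colorings of Section~\ref{sec:color}, $k$ Boolean products decide whether some vertex of color $0$ returns to itself along the colors in cyclic order.
\end{proof}

\begin{lemma}
Transitive closure can be computed in time $\Ot(mn^{1-\delta\eps_0/2}+n^{2+\delta/2})$.
\end{lemma}

\begin{proof}
Contract the strongly connected components, sort topologically, and pad $n$ to a power of two. We want the sets $R[v]=\{v\}\cup\bigcup_{w\to v}R[w]$, stored as Boolean rows of length $n$. Initialize $R[v]=\{v\}$ and process the topological order recursively. To process an interval, process its left half, add the rows of the left half to the rows of their out-neighbors in the right half, and then process the right half. An interval of length at most $n^{\delta/2}$ is processed in order, one edge at a time. Every edge is used once, after the row of its tail has become final, so the result is correct.

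The short intervals contain at most $n^{1+\delta/2}$ edges and cost $O(n^{2+\delta/2})$. In a longer interval, with halves of size $N\ge n^{\delta/2}/2$ and $m'$ edges between them, the middle step is one Boolean product. By Theorem~\ref{thm:product} it costs $\Ot(nN^{1+\delta/2}+m'n/N^{\eps_0})$. Summing over the $O(\log n)$ levels gives the bound.
\end{proof}

These three lemmas prove the theorem.

\section{Flats and Tags}\label{sec:tags}

We begin the proof of Theorem~\ref{thm:core} by fixing constants. Choose an integer $\ell\ge7$ with
\begin{equation}\label{eq:ell}
        \frac{16}{\ell-6}<\delta .
\end{equation}
Let $\F$ be the smallest extension of the given field whose size $s$ is at least $(2\ell^2)^\ell$. Put
\[
        h=\lfloor s/\ell^2\rfloor\ge\frac{s}{2\ell^2},\qquad e=\ell h\le\frac s\ell,
\]
and fix a set $\Gamma\subseteq\F$ of size $h$. The only parameter that grows with $N$ is a positive integer $b$, which we choose in Section~\ref{sec:complexity}. We write $d=s^b$.

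We first build polynomials whose degree drops by one along every direction except their own. We then multiply $b$ of them, so that the total degree drops by $\Omega(b)$.

\subsection{Tags for Lines}

Consider points $(t,z)\in\F\times\F^\ell$. For a \emph{direction} $q\in\Gamma^\ell$, the lines $\{(t,w+tq):t\in\F\}$, $w\in\F^\ell$, partition this space. Define
\[
        \pi_q(t,z)=t^\ell\prod_{p=1}^{\ell}\ \prod_{g\in\Gamma\setminus\{q_p\}}\frac{z_p-gt}{q_p-g}.
\]
This polynomial is homogeneous of degree $e$. For $q'\in\Gamma^\ell$, the value $\pi_q(1,q')$ is $1$ if $q'=q$ and $0$ otherwise. For $0\le a<s$, define
\[
        \theta_{q,a}(t,z)=\begin{cases}t^{a-e}\,\pi_q(t,z)&a\ge e,\\ t^a&a<e.\end{cases}
\]

\begin{lemma}\label{lem:line}
For all directions $q,q'$ and all $w\in\F^\ell$, the polynomial $\theta_{q,a}(t,w+tq')$ has degree at most $a$ in $t$. Its coefficient of $t^a$ is $1$ if $q'=q$. This coefficient is $0$ if $q'\ne q$ and $a\ge e$.
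\end{lemma}

\begin{proof}
The polynomial $\theta_{q,a}$ is homogeneous of degree $a$, so the coefficient in question is $\theta_{q,a}(1,q')$.
\end{proof}

\subsection{Tags for One Block}

A \emph{block} is a product of $b$ copies of the previous space. Let
\[
        T_0=\F^b,\qquad Z_0=(\F^\ell)^b,\qquad \Omega_0=T_0\times Z_0,\qquad E_0=\{0,\dots,s-1\}^b .
\]
Their sizes are $d$, $d^\ell$, $d^{\ell+1}$, and $d$. For $q\in(\Gamma^\ell)^b$ and $w\in Z_0$, the \emph{flat} with direction $q$ and offset $w$ is the map
\[
        \phi_{q,w}:T_0\to\Omega_0,\qquad \phi_{q,w}(t)=\bigl(t,\ (w_p+t_pq_p)_{p\in[b]}\bigr).
\]
For a fixed $q$, the images of the flats partition $\Omega_0$. For $a\in E_0$, the \emph{tag} $\theta_{q,a}$ on $\Omega_0$ is $\prod_{p\in[b]}\theta_{q_p,a_p}(t_p,z_p)$. We use only some of the directions and exponents.

\begin{lemma}\label{lem:code}
There is a set $\cC\subseteq(\Gamma^\ell)^b$ with $d^{\ell-6}\le|\cC|\le d^\ell$, any two members of which differ in at least $5b/\ell$ of the $b$ positions. It can be found in time $\Ot(d^{2\ell})$.
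\end{lemma}

\begin{proof}
Choose words greedily among all $h^{\ell b}\le d^\ell$ candidates. Each chosen word rules out at most $2^b(h^\ell)^{5b/\ell}=2^bh^{5b}$ words. Hence
\[
        |\cC|\ge\Bigl(\frac{h^{\ell-5}}2\Bigr)^b\ge\Bigl(\frac{s^{\ell-5}}{(2\ell^2)^\ell}\Bigr)^b\ge s^{(\ell-6)b}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:signal}
There are an integer $\lambda$ with $b/\ell\le\lambda\le b(s-1)/2$ and a set $S_0\subseteq E_0$ of size at least $d/(4sb)$, such that every $a\in S_0$ has $|a|=\lambda$ and has at most $4b/\ell$ coordinates smaller than $e$. They can be found in time $\Ot(d)$.
\end{lemma}

\begin{proof}
Choose $a\in E_0$ uniformly. By symmetry, $|a|\le b(s-1)/2$ with probability at least $1/2$. The expected number of coordinates smaller than $e$ is $be/s\le b/\ell$. By Markov's inequality, there are more than $4b/\ell$ of them with probability at most $1/4$. So at least $d/4$ vectors satisfy both requirements. Let $\lambda$ be the most frequent value of $|a|$ among these vectors, and let $S_0$ consist of those that attain it. There are at most $sb$ possible values, which gives the size bound. Finally, $\lambda\ge(1-4/\ell)b\ge b/\ell$, since $e\ge1$.
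\end{proof}

Call $a\in E_0$ \textbf{low} if $|a|\le\lambda-b/\ell$. The zero vector is low, and no member of $S_0$ is low. A low vector has sum at least $b/\ell$ below the mean $b(s-1)/2$. By Hoeffding's inequality, the number $d_{\mathrm{low}}$ of low vectors satisfies
\begin{equation}\label{eq:low}
        d_{\mathrm{low}}\le d\cdot\exp\Bigl(-\frac{2b}{\ell^2s^2}\Bigr).
\end{equation}
Thus $S_0$ is an $\Omega(1/\log d)$ fraction of $E_0$, while the low vectors are a $d^{-\Omega(1)}$ fraction. This gap is the source of the speedup.

\begin{lemma}\label{lem:block}
Let $q,q'\in\cC$, $w\in Z_0$, and $a\in S_0$. Expand $\theta_{q,a}\circ\phi_{q',w}$ in the monomial basis on $T_0$.
\begin{enumerate}
\item If $q=q'$, the expansion is $t^a$ plus monomials of total degree less than $\lambda$.
\item If $q\ne q'$, the expansion contains only monomials with low exponents.
\end{enumerate}
\end{lemma}

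\begin{proof}
By Lemma~\ref{lem:line}, the function is a product of univariate polynomials, the $p$-th of degree at most $a_p\le s-1$ in $t_p$. Multiplying out therefore gives its expansion in the monomial basis. If $q=q'$, every factor is monic of degree $a_p$. If $q\ne q'$, then at least $5b/\ell-4b/\ell=b/\ell$ positions have both $q_p\ne q'_p$ and $a_p\ge e$. At each of them the degree is at most $a_p-1$, so the total degree is at most $\lambda-b/\ell$.
\end{proof}

\subsection{Tags for Several Blocks}

One block is enough to make the interference short. To \emph{compute} the interference quickly we use $\ell$ blocks. We can then afford to precompute, for any single block, the results for all of its directions. Let
\[
        \Omega=\Omega_0^\ell,\quad T=T_0^\ell,\quad Z=Z_0^\ell,\quad E=E_0^\ell,\quad \cQ=\cC^\ell,\quad S=S_0^\ell .
\]
For $Q\in\cQ$ and $w\in Z$, define the flat $\phi_{Q,w}:T\to\Omega$ block by block. For a fixed $Q$, every point of $\Omega$ is $\phi_{Q,w}(t)$ for exactly one pair $(w,t)$. For $a\in S$, let $\Theta_{Q,a}:\Omega\to\F$ be the product of the $\ell$ corresponding block tags.

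Call $a\in E$ \textbf{low} if \emph{at least one} of its blocks is low. Again $0$ is low, and no member of $S$ is low.

\begin{corollary}\label{cor:tags}
Let $Q,Q'\in\cQ$, $w\in Z$, and $a\in S$.
\begin{enumerate}
\item For $c\in S$, the coefficient of $t^c$ in $\Theta_{Q,a}\circ\phi_{Q,w}$ is $1$ if $c=a$ and $0$ otherwise.
\item If $Q'\ne Q$, then $\Theta_{Q',a}\circ\phi_{Q,w}$ contains only monomials with low exponents.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first claim, apply the first part of Lemma~\ref{lem:block} in every block; all blocks of $c$ have total degree $\lambda$. For the second, apply its second part in a block where $Q$ and $Q'$ differ.
\end{proof}

\section{Constructing $\cD$}\label{sec:construction}

We index the products by $Q\in\cQ$, the vectors of a product by $i,j\in Z$, and the coordinates of a vector by $S\times S$. So the input consists of vectors
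\[
        x_{Q,i},\ y_{Q,j}\in\F^{S\times S},\qquad D=|S|^2 .
\]
Since $|\cQ|\le|Z|$, this covers every $N\le|\cQ|$, by setting unused vectors to zero.

\subsection{The Tables $F$ and $H$}

For each $Q\in\cQ$, define two functions on $\Omega\times\Omega$ by
\begin{align*}
        F_Q\bigl(\phi_{Q,i}(t),\,v\bigr)&=\sum_{a,c\in S}x_{Q,i}[a,c]\;\psi_a(t)\;\Theta_{Q,c}(v),\\
        H_Q\bigl(u,\,\phi_{Q,j}(t')\bigr)&=\sum_{a,c\in S}y_{Q,j}[a,c]\;\Theta_{Q,a}(u)\;\psi_c(t').
\end{align*}
They are well defined because the flats with direction $Q$ partition $\Omega$. We never compute them individually. We compute only
\[
        F=\sum_{Q\in\cQ}F_Q,\qquad H=\sum_{Q\in\cQ}H_Q,
\]
and the pointwise product $FH$.

Fix a query $(Q,i,j)$. Restrict both tables to the two flats of the query, and expand the restrictions in opposite bases:
\begin{align*}
        F\bigl(\phi_{Q,i}(t),\phi_{Q,j}(t')\bigr)&=\sum_{a,c\in E}\widehat F[a,c]\;\psi_a(t)\,(t')^c,\\
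        H\bigl(\phi_{Q,i}(t),\phi_{Q,j}(t')\bigr)&=\sum_{a,c\in E}\widehat H[a,c]\;t^a\,\psi_c(t').
\end{align*}
Call a pair $(a,c)$ \textbf{low} if $a$ or $c$ is low, that is, if one of its $2\ell$ blocks is low.

\begin{theorem}\label{thm:identity}
For every query $(Q,i,j)$,
\[
        \langle x_{Q,i},y_{Q,j}\rangle
        =\sum_{t,t'\in T}(FH)\bigl(\phi_{Q,i}(t),\phi_{Q,j}(t')\bigr)
        \;-\sum_{(a,c)\ \mathrm{low}}\widehat F[a,c]\,\widehat H[a,c].
\]
\end{theorem}

\begin{proof}
By~\eqref{eq:dual}, the first sum equals $\sum_{a,c\in E}\widehat F[a,c]\widehat H[a,c]$. So the right-hand side is the sum of these products over the pairs in which neither $a$ nor $c$ is low. Fix such a pair.

Let $Q'\ne Q$. For each fixed first argument, $F_{Q'}$ is a linear combination of tags of $Q'$ in its second argument. By the second part of Corollary~\ref{cor:tags}, its restriction contains only low monomials in $t'$. Since $c$ is not low, only $F_Q$ contributes to $\widehat F[a,c]$. The restriction of $F_Q$ is
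\[
        \sum_{a',c'\in S}x_{Q,i}[a',c']\;\psi_{a'}(t)\;\Theta_{Q,c'}\bigl(\phi_{Q,j}(t')\bigr).
\]
Hence $\widehat F[a,c]=0$ if $a\notin S$. If $a,c\in S$, then $\widehat F[a,c]=x_{Q,i}[a,c]$ by the first part of Corollary~\ref{cor:tags}.

In the same way, since $a$ is not low, only $H_Q$ contributes to $\widehat H[a,c]$. This coefficient is $0$ if $c\notin S$, and it is $y_{Q,j}[a,c]$ if $a,c\in S$.

The product of the two coefficients is therefore $x_{Q,i}[a,c]\,y_{Q,j}[a,c]$ when $(a,c)\in S\times S$, and zero otherwise. No pair in $S\times S$ is low, so the sum is the full inner product.
\end{proof}

\subsection{The Tables of Low Coefficients}

The restriction of a table has $d^{2\ell}\ge D$ cells, so a query cannot afford to read it. The next lemma extracts the low coefficients without doing so. We view $\Omega\times\Omega$ as $\Omega_0^{2\ell}$. A query then specifies one flat, with direction in $\cC$, in each of the $2\ell$ blocks.

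\begin{lemma}\label{lem:extract}
Let $K:\Omega_0^{2\ell}\to\F$ be a table, and designate either the monomial or the dual basis for each block. We can preprocess $K$ in time $\Ot(|\cC|\,|\Omega|^2)$ so that, given a flat with direction in $\cC$ in every block, all the low coefficients of the restriction of $K$ can be listed in time $\Ot(d_{\mathrm{low}}\,d^{2\ell-1})$. Both stages apply only linear operations to $K$, and the order of the list is fixed.
\end{lemma}

\begin{proof}
We build one table $K_p$ for each block $p\in[2\ell]$. Go over every direction $q\in\cC$, every offset $w\in Z_0$, and every choice of points of $\Omega_0$ in the other $2\ell-1$ blocks. Expand the function
\[
        t\mapsto K\bigl(\dots,\phi_{q,w}(t),\dots\bigr)
\]
in the basis of block $p$, and store its low coefficients in $K_p$. One expansion costs $\Ot(d)$ by Yates's algorithm. Since $|Z_0|\,d=|\Omega_0|$, the total time is $\Ot(|\cC|\,|\Omega_0|^{2\ell})$.

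Now suppose the flats are given. Fix a block $p$ and a low vector $a\in E_0$. Read from $K_p$ the coefficient at $a$ for the given flat of block $p$, at each of the $d^{2\ell-1}$ points of the product of the other flats. Apply Yates's algorithm in the other blocks. In time $\Ot(d^{2\ell-1})$, this gives all coefficients of the restriction whose exponent in block $p$ is $a$.

There are $2\ell\,d_{\mathrm{low}}$ choices of $(p,a)$, and together they cover all the low coefficients. To avoid repetitions, we output a coefficient only when $p$ is its first low block.
\end{proof}

\subsection{Queries on the Data Structure}

The function \texttt{construct} computes $F$, $H$, and $FH$, and applies Lemma~\ref{lem:extract} to each of them. For $F$ it uses the dual basis in the first $\ell$ blocks and the monomial basis in the last $\ell$. For $H$ it uses the opposite choice. For $FH$ it uses the dual basis in all blocks.

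The query $\texttt{entry}(Q,i,j)$ lists the low coefficients of the three restrictions. The first sum in Theorem~\ref{thm:identity} is the coefficient of $\psi_0(t)\psi_0(t')$ in the restriction of $FH$. Since $(0,0)$ is low, it appears in the third list. The second sum is the inner product of the first two lists. The query returns the difference, which is correct by Theorem~\ref{thm:identity}.

\section{Complexity Analysis}\label{sec:complexity}

\subsection{Bounding the Construction and Query Times}

\begin{lemma}\label{lem:construct}
The function \textup{\texttt{construct}} runs in time $\Ot(|\Omega|^2|\Omega_0|)=\Ot(d^{(2\ell+1)(\ell+1)})$.
\end{lemma}

\begin{proof}
Finding $\cC$ and $S_0$, forming the pointwise product, and the preprocessing of Lemma~\ref{lem:extract} all fit within this bound. It remains to compute $F$; the table $H$ is symmetric.

Fix $u\in\Omega$. For each $Q\in\cQ$, write $u=\phi_{Q,i}(t)$, and for each $c\in S$ compute
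\[
        \xi_u[Q,c]=\sum_{a\in S}x_{Q,i}[a,c]\,\psi_a(t).
\]
This takes time $\Ot(|\cQ||S|^2)$, and $|\cQ||S|^2\le|Z||T|^2=|\Omega|\,d^\ell\le|\Omega||\Omega_0|$. We now have
\[
        F(u,v)=\sum_{Q\in\cQ,\ c\in S}\Theta_{Q,c}(v)\;\xi_u[Q,c].
\]
The matrix of this linear map is the $\ell$-th Kronecker power of the matrix of block tags, whose rows are indexed by $\Omega_0$ and whose columns are indexed by $\cC\times S_0$. That matrix has $|\cC||S_0|\le|\Omega_0|$ columns, and we compute it once in time $\Ot(|\Omega_0|^2)$. Yates's algorithm then gives the whole row $F(u,\cdot)$ with $O(|\Omega||\Omega_0|)$ operations. Summing over $u$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Given $N$, let $b$ be the least positive integer for which $d=s^b$ satisfies $d^{\ell(\ell-6)}\ge N$. Then $|\cQ|\ge N$ by Lemma~\ref{lem:code}. Since $s$ is a constant, $d=\Theta(N^{1/(\ell(\ell-6))})$. By~\eqref{eq:ell},
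\[
        \frac{(2\ell+1)(\ell+1)}{\ell(\ell-6)}=2+\frac{15\ell+1}{\ell(\ell-6)}\le2+\frac{16}{\ell-6}<2+\delta .
\]
So the construction time is $O(N^{2+\delta})$ by Lemma~\ref{lem:construct}.

The dimension is $D=|S_0|^{2\ell}\le d^{2\ell}=O(N^{2/(\ell-6)})=O(N^\delta)$. In the other direction, Lemma~\ref{lem:signal} gives $d^{2\ell}\le(4sb)^{2\ell}D=\Ot(D)$. Put
\[
        \eps=\frac1{\ell^4s^2\ln s}.
\]
Since $b\ln s=\ln d\ge(\ln N)/\ell^2$, inequality~\eqref{eq:low} gives $d_{\mathrm{low}}/d\le N^{-2\eps}$. By Lemma~\ref{lem:extract}, the query time is
\[
        \Ot\bigl(d_{\mathrm{low}}\,d^{2\ell-1}\bigr)=\Ot\bigl(DN^{-2\eps}\bigr)=O(D/N^\eps).
\]

Finally, the data structure is linear in $x$. No branch or address depends on $x$, and $F$ is computed from $x$ by linear operations. Every later multiplication of a value that depends on $x$ is by a constant, by an entry of $H$, or by a coefficient $\widehat H[a,c]$. None of these depends on $x$.
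\end{proof}

\subsection{Limits of the Method}\label{sec:limits}

For small $\delta$ the proof gives $\eps(\delta)=\delta^{O(1/\delta)}$, and Theorem~\ref{thm:layered} iterates this function. The improvements are therefore of theoretical interest only. In particular, our exponent for $k$-cycles still tends to $2$ as $k$ grows. The delay can be any fixed positive power of $m$, but we do not obtain polylogarithmic delay.

The tables are small because a finite space of constant characteristic can be partitioned into lines in very many ways. We do not prove Theorem~\ref{thm:core} over the integers. This is why the Boolean products are randomized, and why the algorithms do not count cycles.

Finally, we accelerate searches whose state is a dense matrix. This does not give a truly subquadratic algorithm for even cycles in undirected graphs, and we leave open whether the $n^2$ term in~\cite{YZ97,JVZ24,SZ26} can be improved.

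\begin{thebibliography}{99}

\bibitem{AV26} J.~Alman and V.~Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.

\bibitem{AYZ95} N.~Alon, R.~Yuster, and U.~Zwick. Color-coding. \emph{J. ACM}, 42(4):844--856, 1995.

\bibitem{AYZ97} N.~Alon, R.~Yuster, and U.~Zwick. Finding and counting given length cycles. \emph{Algorithmica}, 17(3):209--223, 1997.

\bibitem{BS83} W.~Baur and V.~Strassen. The complexity of partial derivatives. \emph{Theoret. Comput. Sci.}, 22(3):317--330, 1983.

\bibitem{BG25} K.~Bringmann and E.~Gorbachev. A fine-grained classification of subquadratic patterns for subgraph listing and friends. In \emph{STOC}, 2025.

\bibitem{CK21} N.~Carmeli and M.~Kr\"oll. On the enumeration complexity of unions of conjunctive queries. \emph{ACM Trans. Database Syst.}, 46(2), 2021.

\bibitem{Cha12} T.~M. Chan. All-pairs shortest paths for unweighted undirected graphs in $o(mn)$ time. \emph{ACM Trans. Algorithms}, 8(4), 2012.

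\bibitem{DKS17} S.~Dahlgaard, M.~B.~T. Knudsen, and M.~St\"ockel. Finding even cycles faster via capped $k$-walks. In \emph{STOC}, 2017.

\bibitem{DVV21} M.~Dalirrooyfard, T.~D. Vuong, and V.~Vassilevska Williams. Graph pattern detection: Hardness for all induced patterns and faster noninduced cycles. \emph{SIAM J. Comput.}, 50(5), 2021.

\bibitem{JVZ24} C.~Jin, V.~Vassilevska Williams, and R.~Zhou. Listing 6-cycles. In \emph{SOSA}, 2024.

\bibitem{KL26} S.~R. Karingula and S.~Lovett. A simplified proof of polynomial improvements for 3SUM and APSP. arXiv:2610.15663, 2026.

\bibitem{LVW18} A.~Lincoln, V.~Vassilevska Williams, and R.~Williams. Tight hardness for shortest cycles and paths in sparse graphs. In \emph{SODA}, 2018.

\bibitem{Maj26} R.~Majdoddin. Thin matrix products up to $D\le N^{0.172}$ and lossless reductions for 3SUM, Exact Triangle and APSP, with 3SUM over abelian groups and a dichotomy for coordinatewise problems. arXiv:2610.17420, 2026.

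\bibitem{NNP26} V.~Nakos, H.~Q. Ngo, and A.~Panayi. Listing even cycles faster than the submodular-width barrier. arXiv:2605.30564, 2026.

\bibitem{Ope26} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, github.com/openai/math, 2026.

\bibitem{Sch81} A.~Sch\"onhage. Partial and total matrix multiplication. \emph{SIAM J. Comput.}, 10(3):434--455, 1981.

\bibitem{Sei95} R.~Seidel. On the all-pairs-shortest-path problem in unweighted undirected graphs. \emph{J. Comput. Syst. Sci.}, 51(3):400--403, 1995.

\bibitem{SZ26} O.~Stern and O.~Zamir. Enumerating small cycles. arXiv:2607.27147, 2026.

\bibitem{UY91} J.~D. Ullman and M.~Yannakakis. High-probability parallel transitive-closure algorithms. \emph{SIAM J. Comput.}, 20(1):100--125, 1991.

\bibitem{Yat37} F.~Yates. \emph{The Design and Analysis of Factorial Experiments}. Imperial Bureau of Soil Science, 1937.

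\bibitem{Yek12} S.~Yekhanin. Locally decodable codes. \emph{Found. Trends Theor. Comput. Sci.}, 6(3):139--255, 2012.

\bibitem{YZ97} R.~Yuster and U.~Zwick. Finding even cycles even faster. \emph{SIAM J. Discrete Math.}, 10(2):209--222, 1997.

\bibitem{YZ04} R.~Yuster and U.~Zwick. Detecting short directed cycles using rectangular matrix multiplication and dynamic programming. In \emph{SODA}, 2004.

\end{thebibliography}

\end{document}
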